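\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\title{The long time existence of the Calabi flow on a toric surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a compact toric K\"ahler surface the Calabi flow starting from any torus invariant metric exists for all time. Nothing is assumed about the K\"ahler class, the initial energy or the Sobolev constants. If the class contains an extremal metric, then the modified Calabi flow converges exponentially fast to an extremal metric.
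\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Extremal K\"ahler metrics are the critical points, in a fixed K\"ahler class, of the $L^2$ norm of the scalar curvature. They include the metrics of constant scalar curvature. Calabi \cite{Ca1,Ca2}, who introduced them, suggested looking for them with the flow
\begin{equation}\label{complex}
\frac{\partial\varphi}{\partial t}=R_\varphi-\underline R .
\end{equation}
X.~X.~Chen conjectured that this flow exists for all time, and Donaldson \cite{D5} expected it to find an extremal metric whenever there is one. A smooth solution exists for a short time, and it continues while the Ricci curvature is bounded \cite{CH1}. It is enough to bound the scalar curvature \cite{ChCh}, or only its $L^p$ norm for some $p$ larger than the complex dimension \cite{LZZ}. Weak solutions exist for all time \cite{St,BDL}. On the other hand, a recent preprint of OpenAI \cite{OAI} constructs a finite time singularity on $\C\mathbb P^{10}$ from $U(10)$-invariant, hence toric, initial data.

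Complex dimension two is the critical case, because the flow controls precisely the $L^2$ norm of the curvature. Here Chen and He \cite{CH2} proved long time existence on toric Fano surfaces under conditions on the class and the initial energy, and Feng and Huang \cite{FH} treated invariant metrics on $\C^2/(\mathbb Z^2+i\mathbb Z^2)$. Huang \cite{H1} gave conditional extension results on toric varieties. Li, Wang and Zheng \cite{LWZ1} have shown that the flow on a K\"ahler surface extends as long as the Sobolev constants stay bounded. This yields long time existence for small energy in certain classes; see \cite{LWZ2} for convergence in that setting.

Let $X$ be a toric surface with Delzant polygon $P=\{\ell_a\ge0\}$. An invariant metric is given by a symplectic potential $u$ on $P$, the model being $u_0=\sum_a\ell_a\log\ell_a$. Its scalar curvature is $A=-\sum(u^{ij})_{ij}$ \cite{Ab}, and (\ref{complex}) becomes
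\begin{equation}\label{symplectic}
\frac{\partial u}{\partial t}=\underline A-A .
\end{equation}
The stationary problem was studied by Donaldson \cite{D1,D2,D3,D4} and by Chen, Li and Sheng \cite{CLS}. For the flow with arbitrary $P$ and arbitrary initial data, Chen, Huang and Sheng \cite{CHS} proved that $u(t)$ obeys uniform estimates on compact subsets of the interior of $P$ up to any finite time. Their theorem allows singularities on the edges and at the vertices. We show that there are none.

\begin{thm}\label{main}
Let $\omega$ be any torus invariant K\"ahler metric on a compact toric surface $X$.
\begin{enumerate}
\item The Calabi flow starting from $\omega$ has a smooth solution for all $t\ge0$. In particular, for every $T<\infty$ and every $k$, we have on the closed polygon
$$
D^2u(t)\ge C(T)^{-1}D^2u_0,\quad \|u(t)-u_0\|_{C^k(P)}\le C(k,T),\quad 0\le t\le T.
$$
\item If $[\omega]$ contains an extremal metric, then the modified Calabi flow starting from $\omega$ converges exponentially fast to an extremal metric.
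\end{enumerate}
\end{thm}

The proof uses neither the interior estimate of \cite{CHS} nor a classification of bubbles. Put $d=\min_a\ell_a$, which is comparable to the Euclidean distance to $\partial P$. The central step says that the Calabi energy cannot accumulate at the boundary.

\begin{thm}\label{key}
If the flow exists on $[0,T)$ with $T<\infty$, then for all $t<T$ and $0<\rho<1/2$,
\begin{equation}\label{decay}
\int_{\{d\le\rho\}}A^2\,dx\le C|\log\rho|^{-5}.
\end{equation}
\end{thm}

Our local estimates lose powers of $|Du|$. So we first need to know that the gradient can only grow very slowly.

\begin{thm}\label{gradient}
If the flow exists on $[0,T)$ with $T<\infty$, then there is a nondecreasing sequence $\Lambda_j\ge j$ such that
\begin{equation}\label{slow}
\log\Lambda_j=o(\sqrt j),\qquad |Du(t,x)|\le C(\Lambda_j+|\log d(x)|)\quad\text{for }t\le T-4^{-j}.
\end{equation}
\end{thm}

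The passage from (\ref{decay}) to the metric is an elliptic statement.

\begin{thm}\label{metric}
If a symplectic potential satisfies $\int_P\big(u^2+(1+|\log d|)^3A^2\big)\,dx\le C_0$, then $C^{-1}D^2u_0\le D^2u\le CD^2u_0$, where $C$ depends only on $P$ and $C_0$.
\end{thm}

Let us describe the difficulties and how they are met.
\begin{enumerate}
\item There is no a priori Sobolev inequality, and the metric might collapse. As a substitute we use that (\ref{symplectic}) is the gradient flow in $L^2(P)$ of a convex functional, a structure that goes back to \cite{Br,CC,D1}. It forces the velocity to change slowly: over $k$ consecutive dyadic time scales it moves by at most $C(k\cdot\text{energy lost})^{1/2}$. As the total energy is finite, one can find about $\sqrt j$ consecutive scales, near the $j$-th one, over which it hardly moves.
\item Such a window gains a factor $2^{c\sqrt j}$, and by Theorem \ref{gradient} this beats every power of $|Du|$. It remains to localize near $\partial P$ with only polynomial losses. We use cut-off functions that depend on the $\ell_a$ alone, and estimate them by Donaldson's differential inequality along lines \cite{D3}. This inequality was first combined with $L^2$ curvature bounds along the flow in \cite{CHS}.
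\item Estimate (\ref{decay}) bounds the volume form, by the auxiliary Monge--Amp\`ere method of Chen and Cheng \cite{ChCh}. This alone does not visibly exclude a Taub--NUT region at a vertex. We therefore divide by a circle action, as in LeBrun's ansatz \cite{LeB}, and obtain uniformly elliptic linear equations in $\R^3$.
\end{enumerate}

\begin{rmk}
Sz\'ekelyhidi \cite[Theorem 16]{Sz} identified the $L^2$ limit of $A(t)$ in terms of the optimal destabilizing convex function, provided the flow exists for all time. On surfaces this proviso can now be dropped. Our argument depends on the torus symmetry throughout, and it does not settle Chen's conjecture for non-invariant metrics on K\"ahler surfaces.
\end{rmk}

\section{Notations and Setup}
The polygon $P$ is closed, and the origin is an interior point. A symplectic potential is a function $u$ such that $u-u_0$ is smooth on $P$, and whose Hessian is positive definite in the interior of $P$ and along the interior of each edge. Then $H=(D^2u)^{-1}$ is smooth on $P$, and $\det H/\prod\ell_a$ is smooth and positive. The map $\xi=Du$ is a diffeomorphism of the interior of $P$ onto $\R^2$. The Legendre transform $\phi(\xi)$ of $u$ is a K\"ahler potential on the open orbit, where $\xi_i=\log|z_i|^2$. We identify invariant functions on $X$ with functions on $P$; the volume form becomes a constant multiple of $dx$. We use the following notations.
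\begin{itemize}
\item $D$ and subscripts: Euclidean derivatives. Also $H:S=H^{ij}S_{ij}$.
\item $\nabla$: the covariant derivative on $X$. For invariant $f$, we have $|\nabla f|^2=H^{ij}f_if_j$ and $\Delta f=(H^{ij}f_j)_i=u_{ij}\partial_{\xi_i}\partial_{\xi_j}f$.
\item $\langle\cD f,\cD k\rangle=H^{ia}H^{jb}f_{ij}k_{ab}$. Up to a constant, $|\cD f|$ is the norm of the $(2,0)$ part of $\nabla^2f$.
\item $|Rm|$: the norm of the tensor $H^{ij}_{\ kl}$ with respect to $D^2u$. It is a constant multiple of the norm of the curvature.
\item $\|\cdot\|_p$: the norm of $L^p(P)$, and $\|\cdot\|=\|\cdot\|_2$. Integrals are over $P$ unless stated otherwise.
\end{itemize}

Let $d\sigma$ be the standard measure on $\partial P$. For $f$ smooth on $P$, and for $f=u$, we have \cite[Lemma 3.3.5]{D1}
\begin{equation}\label{parts}
\int H:D^2f=\int_{\partial P}f\,d\sigma-\int Af .
\end{equation}
By Chern--Weil theory $\|Rm\|\le C(1+\|A\|)$ \cite{Ca1,D2}. If $w=\det H$ and $L=-\log w$, then $H^{ij}_{\ j}=-H^{ij}L_j$, so
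\begin{equation}\label{abreu}
\Delta L=A,\qquad H:D^2w=-Aw .
\end{equation}
For a constant vector $\nu\ne0$ we have Donaldson's inequality \cite[Lemma 3]{D3}
\begin{equation}\label{line}
\partial_\nu^2(1/u_{\nu\nu})\le|Rm| .
\end{equation}
Indeed, $1/u_{\nu\nu}$ is the minimum of $H(\mu,\mu)$ over covectors with $\mu(\nu)=1$, and $|\partial_\nu^2H(\mu,\mu)|\le|Rm|\,H(\mu,\mu)\,u_{\nu\nu}$.

We fix an affine function $\alpha$ and consider the flow
\begin{equation}\label{flow}
\frac{\partial u}{\partial t}=-B,\qquad B=A-\alpha .
\end{equation}
For $\alpha=\underline A$ this is (\ref{symplectic}). Another choice of $\alpha$ changes $u(t)$ by an affine function and leaves $H$ and $A$ unchanged. We write $H_t,B_t$ for the values at time $t$. Since $\partial_tH=H\,D^2B\,H$, (\ref{parts}) gives, for fixed smooth $f$,
\begin{equation}\label{test}
\frac d{dt}\int Bf=-\int\langle\cD B,\cD f\rangle .
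\end{equation}
Hence $E(t)=\|B_t\|^2$ satisfies $E'=-2\|\cD B\|^2$, and $\|A\|$ and $\|Rm\|$ are bounded along the flow. In statements about one potential, constants depend only on $P$, $\alpha$ and the assumed bounds, which always include a bound for $\|A\|$. In statements about the flow they may depend on the solution, but never on the time or the scale.

We will finish by applying the following case of \cite[Theorems 1.2 and 1.3]{LZZ}.

\begin{thm}[Li--Zhang--Zheng]\label{LZZ}
Let a Calabi flow on a compact K\"ahler surface exist on $[0,T)$, and suppose that the $L^p$ norm of its scalar curvature, in the evolving metric, is uniformly bounded for some $p>2$. If $T<\infty$, the flow extends past $T$. If $T=\infty$, the class contains an extremal metric, and the initial metric is invariant under the imaginary part of the extremal vector field, then the modified flow converges exponentially fast to an extremal metric.
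\end{thm}

\section{Gradient Control}
This section proves Theorem \ref{gradient}. We first show that $|Du|$ cannot rise much above the last level at which a definite amount of energy sits. We then show that this level grows by at most a fixed factor during any period in which the velocity is almost constant. Finally we count such periods.

We have $L=-\sum\log\ell_a+O(1)$ and $\xi=\sum(\log\ell_a)D\ell_a+O(1)$, with errors depending on $u$. So there is $c_0>0$, depending only on $P$, such that $L-c_0|\xi|$ is bounded below for each $u$. Define
$$
\Lambda(u)=\min\big\{\Lambda\ge1:\ \|A\|_{L^2(\{|Du|>\Lambda\})}\le c_0\big\}.
$$

\begin{lemma}\label{gap}
We have $L\ge-C$ and $|Du|\le C(\Lambda(u)+|\log d|)$.
\end{lemma}

\begin{proof}
The function $w$ vanishes on $\partial P$. By (\ref{abreu}) and the Alexandrov maximum principle, $\sup w\le C\|A\sqrt w\|\le C(\sup w)^{1/2}$. Thus $L\ge-C$.

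Write $\Lambda=\Lambda(u)$ and regard $L$ as a function of $\xi$. For $|p|<c_0$ the function $L-p\cdot\xi$ has a minimum point $\xi_p$. At this point $D_\xi L=p$ and $D_\xi^2L\ge0$, so $\det D^2_\xi L\cdot\det D^2u\le A^2/4$ by (\ref{abreu}). Since $d\xi=\det D^2u\,dx$, the set of $p$ with $|\xi_p|>\Lambda$ has measure at most $c_0^2/4$. Given $\xi$, the set $\{|p|<c_0,\ p\cdot\xi\ge c_0|\xi|/2\}$ has measure greater than $c_0^2/2$. It therefore contains some $p$ with $|\xi_p|\le\Lambda$, and
$$
L(\xi)\ge L(\xi_p)+p\cdot(\xi-\xi_p)\ge c_0|\xi|/2-c_0\Lambda-C .
$$
It follows that $|\{|Du|>s\}|=\int_{|\xi|>s}e^{-L}d\xi\le Ce^{c_0\Lambda-c_0s/3}$. By convexity, $|Du|\ge|Du(x)|/2$ on a sector with vertex $x$, opening $2\pi/3$ and radius $d(x)/C$. Comparing areas completes the proof.
\end{proof}

For two potentials $v,u$, let $\lambda_1,\lambda_2$ be the eigenvalues of $(D^2v)^{-1}D^2u$ and put
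$$
\cK(v,u)=\sum_i(\lambda_i-1-\log\lambda_i)\ge0 .
$$
This is a smooth function on $P$. Along the flow we write $\cK(t,s)=\cK(u(t),u(s))$ and $E_\chi(t)=\int\chi B_t^2$.

\begin{lemma}\label{velocity}
For $\chi\in C^\infty(P)$ and $t<t'$,
$$
\int_t^{t'}\!\!\int\chi(B_t-B_s)^2\,ds+2\int\chi\,\cK(t,t')=\int_t^{t'}\big(E_\chi(t)-E_\chi(s)-2\mathcal R(s)\big)\,ds,
$$
where $\mathcal R(s)=\int(H_s-H_t):(2D\chi\otimes DB_s+B_sD^2\chi)$.
\end{lemma}

\begin{proof}
We have $\partial_s\cK(t,s)=(H_s-H_t):D^2B_s$. Hence, by (\ref{parts}),
$$
\int\chi(B_t-B_s)B_s=\int(H_s-H_t):D^2(\chi B_s)=\frac d{ds}\int\chi\,\cK(t,s)+\mathcal R(s).
$$
Now use $(B_t-B_s)^2=B_t^2-B_s^2-2(B_t-B_s)B_s$ and integrate in $s$.
\end{proof}

Taking $\chi=1$ gives in particular
\begin{equation}\label{bregman}
\int\cK(t,s)\le C(s-t),\qquad t<s.
\end{equation}
In the rest of this section $T<\infty$, and for large $j$ we set
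$$
t_j=T-4^{-j},\qquad I_j=[t_j,t_{j+1}],\qquad\Lambda_j=j+\sup_{t\le t_j}\Lambda(u(t)).
$$
Let $o_j$ be the diameter of $\{B_t:t\in I_j\}$ in $L^2(P)$. For $t\in I_j$, Lemma \ref{velocity} with $\chi=1$ and $t'=t_{j+2}$ shows that the squared distance from $B_t$ to the time average of $B$ over $I_{j+1}$ is at most $C(E(t_j)-E(t_{j+2}))$. Therefore
\begin{equation}\label{square}
\sum_j o_j^2<\infty .
\end{equation}

\begin{prop}\label{reset}
Let $\bar B$ be the time average of $B$ over $I_{j-1}$. If $t\in[t_j,T)$ and $\|B_t-\bar B\|\le c_0/2$, then $\Lambda(u(t))\le C\Lambda_j$.
\end{prop}

\begin{proof}
Put $h=4^{-j}$. Let $v$ be $u(t_{j-1})$ or $u(t_j)$. By Lemma \ref{gap}, for $x\in P$, $0<r<1$ and $x'$ in a fixed small disc about the origin,
\begin{equation}\label{modulus}
|v((1-r)x+rx')-v(x)|\le Cr(\Lambda_j+|\log r|).
\end{equation}
Since $3h\bar B=u(t_{j-1})-u(t_j)$, averaging over $x'$ gives
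$$
|\bar B|\le Cr^{-1}\|\bar B\|+Ch^{-1}r(\Lambda_j+|\log r|).
$$
We choose $r=(h/\Lambda_j)^{1/2}$, for which $|\log r|\le C\Lambda_j$, and obtain
\begin{equation}\label{supbar}
|\bar B|\le C(\Lambda_j/h)^{1/2}.
\end{equation}

Next we estimate the set where $u=u(t)$ is steep, by comparing $u$ with a convex truncation in the spirit of \cite{D4}. Let $v(x)=u(t_j,(1-h/\Lambda_j)x)$. This function has Lipschitz constant $s_0\le C\Lambda_j$, and $\|u-v\|\le Ch$ by (\ref{modulus}) and (\ref{flow}). Fix a unit vector $e$ and $s\ge s_0$. Define
$$
g(x)=\min\{u(x-\tau e)+s\tau:\ \tau\ge0,\ x-\tau e\in P\},\qquad f=u-g\ge0 .
$$
Then $g$ is convex and continuous on $P$. On a chord in direction $e$, with parameter $\tau$, the function $f$ vanishes up to the point $\tau_0$ where $u_e=s$, and $f'=u_e-s$ afterwards.

Approximate $g$ by smooth convex functions, by dilating and mollifying. As $g=u$ on the open set $\{u_e<s\}$, (\ref{parts}) and Fatou's lemma give $\int_{\partial P}g-\int Ag\ge2|\{u_e<s\}|$. For $u$ itself, $\int_{\partial P}u-\int Au=2|P|$. Subtracting,
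$$
\int_{\partial P}f\,d\sigma\le2|\{u_e\ge s\}|+C\|f\| .
$$
On a chord, for $\tau>\tau_0$, the function $f$ is convex and $f'\le(u-v)'$. So with $\tau'=(\tau+\tau_0)/2$,
$$
f(\tau)\le2\big(f(\tau)-f(\tau')\big)\le2|u-v|(\tau)+2|u-v|(\tau').
$$
Thus $\|f\|\le Ch$. Let $G(s)=\int(u_e-s)_+$. Integrating along the chords shows $G(s)\le C\int_{\partial P}f\,d\sigma$. We conclude that
$$
G(s)\le-CG'(s)+Ch,\qquad s\ge s_0 .
$$
Since $|G'|\le|P|$, we get $G(s_0)\le C$, and then $G(s_0+Cj)\le Ch$. Applying this to the four coordinate directions, we find for every sufficiently large constant $b$ that
$$
|\{|Du|>b\Lambda_j\}|\le\frac{Ch}{b\Lambda_j}.
$$
By (\ref{supbar}), the $L^2$ norm of $A=(B_t-\bar B)+\bar B+\alpha$ on this set is at most $c_0/2+Cb^{-1/2}$. This is at most $c_0$ for a fixed large $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gradient}]
Choose $j_0$ so that $o_i\le c_0/8$ for $i\ge j_0-1$. Given $j_n$, let $j_{n+1}$ be the largest $k$, possibly infinite, with $\sum_{i=j_n-1}^{k-1}o_i\le c_0/2$. Proposition \ref{reset} gives $\Lambda_k\le k+C\Lambda_{j_n}$ for $j_n\le k\le j_{n+1}$. If $j_{n+1}$ is finite, then $\sum_{i=j_n}^{j_{n+1}-1}o_i\ge c_0/4$ by maximality. So the number of $j_n\le k$ is at most $1+(4/c_0)\sum_{i\le k}o_i$, which is $o(\sqrt k)$ by (\ref{square}). Hence $\log\Lambda_k=o(\sqrt k)$, and Lemma \ref{gap} gives (\ref{slow}).
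\end{proof}

\section{Curvature Control}
We now prove Theorem \ref{key}. For later use we allow $T=\infty$, in which case the gradient bound in (\ref{slow}) is required for all $t$.

\begin{prop}\label{general}
If a solution of (\ref{flow}) on $[0,T)$, $T\le\infty$, satisfies (\ref{slow}), then it satisfies (\ref{decay}).
\end{prop}

We begin with estimates for a single potential. Suppose that $|Du|\le C(\Lambda+|\log d|)$ with $\Lambda\ge1$. Fix a small $\delta>0$ and put
$$
M=\Lambda+|\log\delta|,\qquad N=\delta^{-1}+\|\cD B\| .
$$

\begin{lemma}\label{interior}
We have $\sup_{\{d\ge\delta\}}|B|\le CM^2N$. For $\rho\le\delta$,
\begin{equation}\label{layer}
\int_{\{d\le2\rho\}}B^2\le CM^4\rho\,\delta N^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Q$ be a coordinate square of side $r$ with $3Q\subset P$, and suppose $|Du|\le M_Q$ on $3Q$, where $M_Q\ge1$. Take a horizontal line meeting $Q$, and let $R$ be the $L^2$ norm of $|Rm|$ on its intersection with $3Q$. Suppose $1/u_{11}=\epsilon$ at a point of $Q$ on this line. In one of the two directions the derivative of $1/u_{11}$ at that point is nonpositive. In that direction, (\ref{line}) gives $1/u_{11}\le\epsilon+R\tau^{3/2}$ at distance $\tau\le r$. Consequently
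$$
2M_Q\ge\int u_{11}\,dx_1\ge\frac1{2\epsilon}\min\{r,(\epsilon/R)^{2/3}\},
$$
that is, $u_{11}\le C(M_Q/r+M_Q^3R^2)$ (compare \cite[Lemma 4]{D3} and \cite[Lemma 3.3]{CHS}). Multiply by $u_{11}$ and integrate, first along the line and then over the lines. Doing the same for $u_{22}$, we get $\|D^2u\|_{L^2(Q)}\le CM_Q^2$. Now $|D^2B|\le|D^2u||\cD B|$, and $W^{2,1}\subset L^\infty$ in the plane. So there is an affine function $l$ with
\begin{equation}\label{affine}
\sup_Q|B-l|\le C\int_Q|D^2B|\le CM_Q^2\|\cD B\|_{L^2(Q)} .
\end{equation}
Taking $r=\delta/C$ and using $\|B\|\le C$ proves the first assertion.

For small $r$, define $b(r)\in L^2(\partial P)$ by $b(r)(x)=B((1-r)x)$. The combination $2b(r/2)-3b(r)+b(2r)$ vanishes when $B$ is affine. Apply (\ref{affine}) to a chain of boundedly many overlapping squares of side $r/C$, and integrate over $x\in\partial P$. This gives
$$
\|2b(r/2)-3b(r)+b(2r)\|_{L^2(\partial P)}\le Cr^{1/2}(\Lambda+|\log r|)^2\|\cD B\| .
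$$
The combination equals $2\big(b(r/2)-b(r)\big)-\big(b(r)-b(2r)\big)$. Hence the successive differences are summable, and for $r\in[\delta,2\delta]$ and all $i\ge0$,
$$
\|b(2^{-i}r)\|_{L^2(\partial P)}\le C\big(\|b(r)\|_{L^2(\partial P)}+\|b(2r)\|_{L^2(\partial P)}+\delta^{1/2}M^2\|\cD B\|\big).
$$
Square this and average over $r$. The mean of $\|b\|^2_{L^2(\partial P)}$ over $[2^{-i}\delta,2^{1-i}\delta]$ is then at most $CM^4\delta N^2$. Summing over the layers gives (\ref{layer}) when $\rho\le\delta/C$. For larger $\rho$ it follows from $\|B\|\le C$.
\end{proof}

\subsection{A cut-off function along the boundary}
Fix a smooth nondecreasing function $\vartheta$ with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. For small $\rho$ let
$$
\chi_\rho=1-\prod_a\vartheta(\ell_a/\rho),\qquad
\Theta_\rho=\rho^{-2}\sum_a|\nabla\ell_a|^2\,\mathbf 1_{\{d\ge\rho,\ \ell_a\le2\rho\}} .
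$$
Then $\chi_\rho$ is nondecreasing in $\rho$, equals $1$ on $\{d\le\rho\}$, and vanishes on $\{d\ge2\rho\}$. Moreover $|\nabla\chi_\rho|^2+|\cD\chi_\rho|\le C\Theta_\rho$.

\begin{lemma}\label{cutoff}
For $\rho\ge\delta$ we have $\Theta_\rho\le C/\rho+\beta$, where $\beta\ge0$, $\int\beta^3\le CM/\rho$ and $\int\beta^2\le CM$.
\end{lemma}

\begin{proof}
We treat one term, in lattice coordinates with $\ell_a=x_1$. Let $x$ be a point with $d(x)\ge\rho$ and $x_1\le2\rho$, and put $q=H^{11}(x)$. For $\nu=(x_1,y)$ we have $u_{\nu\nu}(x)=x_1^2/q+u_{22}(x)(y-y_0)^2$ for some $y_0$. So $u_{\nu\nu}(x)\le2x_1^2/q$ when $|y-y_0|\le Y$, where $Y=x_1(qu_{22})^{-1/2}$.

For almost every $y$, the ray $x-\tau\nu$ leaves $P$ through the interior of an edge $\{\ell_b=0\}$, at some $\tau_y\le1$. By the boundary behaviour of $u$, the function $1/u_{\nu\nu}$ vanishes there and has $\tau$-derivative $-\tau_y/\ell_b(x)$. Taylor's formula and (\ref{line}) give
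$$
\frac1{u_{\nu\nu}(x)}\le\frac1\rho+\int_0^{\tau_y}\tau\,|Rm|(x-\tau\nu)\,d\tau .
$$
Average over $|y-y_0|\le Y$. The map $(\tau,y)\mapsto x-\tau\nu$ has Jacobian $\tau x_1$, and its image lies in a triangle of area $Yx_1$. By the Cauchy--Schwarz inequality,
$$
\frac q{2x_1^2}\le\frac1\rho+\frac{C}{(Yx_1)^{1/2}},\qquad\text{that is,}\qquad q\le C\rho+C\rho\,(qu_{22})^{1/4}.
$$
Thus either $q\le C\rho$ or $q^3\le C\rho^4u_{22}$. Let $\beta=q/\rho^2$ where $q>C\rho$, and $\beta=0$ elsewhere. Then $\beta^3\le C\rho^{-2}u_{22}$ and $\beta^2\le\rho\beta^3$. Finally, the integral of $u_{22}$ over $\{d\ge\rho,\ x_1\le2\rho\}$ is at most $C\rho M$.
\end{proof}

\begin{prop}\label{flux}
Let $\rho\ge2\delta$. Suppose that $\Theta\ge0$ is supported in $\{d\ge\rho\}$, and that $\Theta\le C/\rho+\beta$ with $\beta\ge0$ and $\int\beta^3\le CM/\rho$. Then
$$
\int\big(\Theta|\nabla B|^2+\Theta^2B^2\big)\le CM^5(\delta/\rho)^{1/3}N^2 .
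$$
\end{prop}

\begin{proof}
Let $\zeta=1-\chi_\delta$ and $K=M^2N$. By Lemma \ref{interior}, $|B|\le CK$ on the support of $\zeta$. Put
$$
J_1=\int\zeta^2|\nabla B|^2,\qquad J_2=\int\zeta^4|\nabla B|^4,
$$
$$
J_3=\int\zeta^4|\nabla^2B|^2,\qquad J_4=\int\zeta^2|\nabla\zeta|^2|\nabla B|^2,
$$
and $S=J_3+J_4$. We apply Lemma \ref{cutoff} at scale $\delta$ to $|\nabla\zeta|^2$, and integrate by parts on $X$. This gives
\begin{align*}
J_1&\le C\|B\|J_3^{1/2}+C\int B^2|\nabla\zeta|^2\le C(S^{1/2}+\delta^{-1}+M^{1/2}K),\\
J_2&=-\int B\operatorname{div}(\zeta^4|\nabla B|^2\nabla B)\le CKJ_2^{1/2}S^{1/2},\\
J_3&\le C\int\zeta^4\big(|\cD B|^2+|Rm||\nabla B|^2\big)+CJ_4\le C(N^2+J_2^{1/2}+J_4),\\
J_4&\le C(\delta^{-1}J_1+M^{1/2}J_2^{1/2}).
\end{align*}
The third line is the K\"ahler Bochner formula: after two integrations by parts, the $(1,1)$ part of the Hessian is exchanged for the $(2,0)$ part, a Ricci term, and terms bounded by $(J_3J_4)^{1/2}$.

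As $\delta^{-1}\le N\le K$, these four inequalities imply $S\le C(MK^2+M^{1/2}KS^{1/2})$. So $S\le CMK^2$, and therefore
$$
J_1\le CM^{5/2}N\le CM^{5/2}\delta N^2,\qquad J_2\le CM^9N^4 .
$$
Since $\zeta=1$ on the support of $\Theta$, H\"older's inequality yields
\begin{align*}
\int\Theta|\nabla B|^2&\le C\rho^{-1}J_1+\|\beta\|_3(J_1J_2)^{1/3}\le CM^5(\delta/\rho)^{1/3}N^2,\\
\int\Theta^2B^2&\le C\rho^{-2}+C\|\beta\|_3^2K^{4/3}\le CM^4(\delta/\rho)^{2/3}N^2.\qedhere
\end{align*}
\end{proof}

\subsection{Evolution of the energy in a boundary layer}
Assume (\ref{slow}). Fix a terminal time $T'<T$, and redefine $t_j=T'-4^{-j}$ and $I_j=[t_j,t_{j+1}]$. No constant below depends on $T'$. For $\chi=\chi_{2^{-m}}$ and $j>m$, put
$$
D_j=\int_{I_j}\!\int\chi|\cD B|^2\,dt,\qquad\eta(j,m)=\Lambda_{j+2}^3\,2^{-(j-m)/6}.
$$

\begin{lemma}\label{local}
For $t_j\le t\le t'\le t_{j+2}$,
\begin{equation}\label{localenergy}
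\Big|E_\chi(t')-E_\chi(t)+2\int_t^{t'}\!\!\int\chi|\cD B|^2\,ds\Big|\le C\eta(j,m).
\end{equation}
For $t,\tilde t\in I_j$,
\begin{equation}\label{localosc}
\int\chi(B_t-B_{\tilde t})^2\le C\big(D_j+D_{j+1}+\eta(j,m)\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $\rho=2^{-m}$, $\delta=2^{-j}$ and $\Lambda=\Lambda_{j+2}$ on $[t_j,t_{j+2}]$. Then $M\le C\Lambda_{j+2}$. The energy identity gives $\int_{t_j}^{t_{j+2}}N^2\,dt\le C$. By (\ref{test}), $E_\chi'=-2\int\langle\cD B,\cD(\chi B)\rangle$. Hence, by Lemma \ref{cutoff} and Proposition \ref{flux},
$$
\Big|E_\chi'+2\int\chi|\cD B|^2\Big|\le CN\Big(\int\Theta_\rho|\nabla B|^2+\Theta_\rho^2B^2\Big)^{1/2}\le C\eta(j,m)N^2 .
$$
This proves (\ref{localenergy}).

Now let $t\in I_j$ and $t\le s\le t_{j+2}$. We estimate the term $\mathcal R(s)$ of Lemma \ref{velocity}. Diagonalize $H_t$ with respect to $H_s$, and use $(\lambda-1)^2\le C(1+\lambda)(\lambda-1-\log\lambda)$. For covectors $\mu,\mu'$ this gives
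$$
|(H_t-H_s)(\mu,\mu')|\le C\,\cK(t,s)^{1/2}\big((H_t+H_s)(\mu,\mu)\big)^{1/2}H_s(\mu',\mu')^{1/2}.
$$
Let $\Theta=\Theta_\rho(u(t))+\Theta_\rho(u(s))$. By (\ref{bregman}) and Proposition \ref{flux} at time $s$,
$$
|\mathcal R(s)|\le C\Big(\int\cK(t,s)\Big)^{1/2}\Big(\int\Theta|\nabla B_s|^2+\Theta^2B_s^2\Big)^{1/2}\le C\delta\,\eta(j,m)N(s).
$$
So $\int_t^{t_{j+2}}|\mathcal R|\,ds\le C\delta^2\eta(j,m)$. Together with (\ref{localenergy}), Lemma \ref{velocity} shows that the mean of $\int\chi(B_t-B_s)^2$ over $s\in I_{j+1}$ is bounded by the right side of (\ref{localosc}). The same holds for $\tilde t$, and the triangle inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{general} and Theorem \ref{key}]
Let
$$
e(m)=\sup_{t<T}\int\chi_{2^{-m}}B_t^2 .
$$
This is a bounded nonincreasing sequence. Put $T_0=\min\{1,T/2\}$. The times $t\le T_0$ contribute at most $C2^{-m}$, so we consider $T'\in[T_0,T)$. Fix a small $\theta>0$, let $m$ be large depending on $\theta$, and put $k=\lceil\theta\sqrt m\,\rceil$ and $\chi=\chi_{2^{-m}}$. The constants $C$ below do not depend on $\theta$.

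For $2m\le i\le3m$ we have $\eta(i,m)\le2^{-m/7}$. By (\ref{localenergy}), $\sum_{i=2m}^{3m}D_i\le e(m)+2^{-m/8}$. So there is $j$ with $2m\le j\le3m-2k$ and
$$
D_j+\dots+D_{j+2k}\le\frac{Ck}m\big(e(m)+2^{-m/8}\big).
$$
Choose $t\in I_j$ with $\|\cD B_t\|^2\le C4^j$, and let $t'=t_{j+2k}$. By (\ref{localosc}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{window}
\int\chi(B_t-B_{t'})^2\le C\theta^2e(m)+2^{-m/9}.
\end{equation}
Let $m'=j+k$ and $\chi'=\chi_{2^{-m'}}\le\chi$. At time $t$, (\ref{layer}) with $\delta=2^{-j}$ gives
\begin{equation}\label{start}
E_{\chi'}(t)\le C\Lambda_{j+2}^4\,2^{-k}.
\end{equation}
From $t'$ onwards we use (\ref{localenergy}) for $\chi'$:
\begin{equation}\label{end}
E_{\chi'}(T')\le E_{\chi'}(t')+C\sum_{i\ge m'+k}\Lambda_{i+2}^3\,2^{-(i-m')/6}.
\end{equation}
Recall that $\log\Lambda_i=o(\sqrt i)$, and note that $\sqrt i\le\sqrt{3m}+(i-m')$ for $i\ge m'$. Hence both the right side of (\ref{start}) and the last term of (\ref{end}) are at most $2^{-k/7}$ for large $m$. Combining (\ref{window})--(\ref{end}) and using $m'\le3m$, we obtain
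$$
e(3m)\le C\theta^2e(m)+2^{-\theta\sqrt m/8}
$$
for all large $m$. Choose $\theta$ with $C\theta^2\le3^{-6}$. Iteration gives $e(m)\le Cm^{-5}$, which implies (\ref{decay}). Theorem \ref{key} now follows from Theorem \ref{gradient}.
\end{proof}

\section{Metric Control}
In this section $u$ satisfies the hypothesis of Theorem \ref{metric}. Let $\omega,\omega_0$ be the K\"ahler forms on $X$ defined by $u,u_0$, with potentials $\phi,\phi_0$, and let $F=\log(\omega^2/\omega_0^2)$. We bound $F$ first, following Chen and Cheng \cite{ChCh}. Then we bound the metric in the coordinates of \cite{LeB}. We write $a\sim b$ for $C^{-1}b\le a\le Cb$.

\begin{lemma}\label{volume}
We have $|u|\le C$ and $|F|\le C$.
\end{lemma}

\begin{proof}
By convexity,
\begin{equation}\label{crude}
|Du|\le C\|u\|\,d^{-2}.
\end{equation}
So the set $\{|Du|>\Lambda\}$ lies in $\{d\le C\Lambda^{-1/2}\}$, and the hypothesis gives $\Lambda(u)\le C$. By Lemma \ref{gap}, $|\xi|\le C(1+|\log d|)$. Hence $|u|\le C$, and $|\phi-\phi_0|\le C$ by Legendre duality.

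Let $L_0=-\log\det D^2\phi_0$, a function of $\xi$. Then $F=L_0-L\le C(1+|\xi|)$. So the smooth function $\Phi=1+A^2+(\log(1+e^F))^2$ satisfies $\int(1+|\xi|)^3\Phi\,dx\le C$. By Yau's theorem \cite{Y} there is an invariant metric $\hat\omega\in[\omega]$ with $\hat\omega^2=c\,\Phi\,\omega^2$, where $c=|P|/\int\Phi\sim1$. Its symplectic potential $\hat u$ obeys
$$
\int|D\hat u|^3dx=c\int|\xi|^3\Phi\,dx\le C .
$$
By Morrey's inequality, after adding a constant we have $|\hat u|\le C$. Thus its K\"ahler potential satisfies $|\hat\phi-\phi|\le C$.

Put $\tau=\Delta\phi_0=\operatorname{tr}_\omega\omega_0\ge2e^{-F/2}$. We have $\Delta\phi=2$ and $\Delta\hat\phi\ge2\sqrt{c\Phi}$. Also $|\Delta L_0|\le C_1\tau$, since the Ricci curvature of $\omega_0$ is bounded. By (\ref{abreu}), the smooth functions
$$
G_\pm=\pm F+c^{-1/2}(\hat\phi-\phi)+(C_1+1)(\phi_0-\phi)
$$
on $X$ satisfy $\Delta G_\pm\ge\sqrt\Phi+\tau-C$. At a maximum point of $G_\pm$ both $\Phi$ and $\tau$ are bounded, so $|F|\le C$ there. Therefore $\pm F\le C$ everywhere.
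\end{proof}

Fix a vertex, and take lattice coordinates in which it is the origin and the two edges through it lie on the positive axes. Let $P^*$ be $P$ with the other edges removed. Its preimage in $X$ is a chart $\C^2$ with $\xi_i=\log|z_i|^2$. The function $\kappa=e^{-\xi_1-\xi_2}\det H$ is smooth on this chart, and it is $e^F$ times a fixed positive function. Over a compact subset of $P^*$, convexity and Lemma \ref{volume} give
\begin{equation}\label{chart}
\xi_1,\xi_2\le C,\qquad\kappa\sim1 .
\end{equation}
Put $y=x_1-x_2$ and $s=\xi_1+\xi_2$, and define
$$
\pi=(y,2z_1z_2):\C^2\to\R\times\C=\R^3,\qquad r=|2z_1z_2|=2e^{s/2}.
$$
The function $s$ is the derivative of $u$ in the direction $(1,1)$, so it is strictly increasing on each line $y=\mathrm{const}$. Thus $\pi$ identifies the quotient of $\C^2$ by $(z_1,z_2)\mapsto(e^{i\theta}z_1,e^{-i\theta}z_2)$ with an open subset of $\R^3$. It is a submersion away from $z=0$. For $K\subset P^*$ we denote by $\pi(K)$ the image of the part of $X$ over $K$.

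\begin{lemma}\label{room}
Let $K\subset P^*$ be compact and let $K'$ be a compact neighbourhood of $K$ in $P^*$. Then $\pi(K')$ contains the $c$-neighbourhood of $\pi(K)$, where $c>0$ depends only on $K$, $K'$, $P$ and $C_0$.
\end{lemma}

\begin{proof}
It suffices to show that points of $K'$ which are a definite distance apart have values of $(y,r)$ a definite distance apart. If not, we find potentials $u_n$ and points $x_n\to x$, $x_n'\to x'\ne x$ in $K'$ for which the differences of $y$ and of $r$ tend to zero. Then $x'-x$ is parallel to $(1,1)$, and the open segment from $x$ to $x'$ lies in the interior of $P$.

Along a subsequence, $u_n$ converges locally uniformly in the interior to a convex function. By Lemma \ref{gap}, $\det D^2u_n\ge C^{-1}$. In dimension two this forces the limit to be strictly convex, by Alexandrov's theorem (see \cite{Fi}). Hence, across the middle third of the segment from $x_n$ to the point near $x'$ with the same value of $y$, the function $s$ stays bounded and changes by a definite amount. By monotonicity of $s$ on the lines $y=\mathrm{const}$, the values of $r$ at $x_n$ and $x'_n$ differ by a definite amount. This is a contradiction.
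\end{proof}

In the coordinates $(y,s)$, let $V=\partial_y\xi_1=-\partial_y\xi_2$. Direct computation gives $|\nabla y|^2=1/V$, $\langle\nabla y,\nabla s\rangle=0$, $|\nabla s|^2=1/(wV)$ and $\partial_sx_2=wV$. Since $w=\kappa r^2/4$, it follows that
\begin{equation}\label{lebrun}
|\nabla f|^2=\frac{f_y^2+\kappa^{-1}f_r^2}V,\qquad\partial_rx_2=\frac{\kappa Vr}2,\qquad dx=\frac{\kappa V}2\,r\,dr\,dy .
\end{equation}
Therefore $\kappa V\Delta=\cP$, where
$$
\cP=\partial_y(\kappa\,\partial_y)+\Delta_{\C}
$$
and $\Delta_\C$ is the Euclidean Laplacian of the plane. This operator is uniformly elliptic by (\ref{chart}). Let $\Gamma=\{r=0,\ y\le0\}$. Then
\begin{equation}\label{system}
\begin{gathered}
\cP\log\kappa=-A\kappa V\ \text{ off the origin},\qquad\cP\xi_1=4\pi\,\mathcal H^1|_\Gamma,\\
\partial_y^2(\kappa V)+\Delta_\C V=-4\pi\delta_0 .
\end{gathered}
\end{equation}
The first equation is (\ref{abreu}). For the second, note that $\Delta\xi_i=0$, that $\xi_1$ is smooth off $\Gamma$, and that $\xi_1=2\log(r/2)-\xi_2$ with $\xi_2$ smooth near $\Gamma\setminus\{0\}$. There is no extra mass at the origin, because for each fixed $u$ the Euclidean gradient of $\xi_1$ is $O(1/r)$. The third equation is the $y$-derivative of the second. In the next proposition, $\partial$ denotes the Euclidean gradient in $\R^3$.

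\begin{prop}\label{quotient}
Let $K\subset P^*$ be compact and convex, and let it contain the vertex. At every point $p\ne0$ of $\pi(K)$ we have $V\sim|p|^{-1}$. Moreover $|\partial\xi_1|\le C|p|^{-1}$ if $y\ge0$, and $|\partial\xi_2|\le C|p|^{-1}$ if $y\le0$.
\end{prop}

\begin{proof}
Let $c$ be given by Lemma \ref{room}, and let $p\ne0$ lie within distance $c/2$ of $\pi(K)$. By symmetry we may assume $y(p)\ge0$. Put $R=\min\{|p|,c\}$. Since $\pi(K)$ is bounded, $R\sim|p|$. Write $U_\sigma$ for the ball of radius $\sigma$ about $p$.

Let $G$ be the Green function of $-\cP$ on $U_{c/2}$. It satisfies $0\le G(p_1,p')\le C|p_1-p'|^{-1}$ \cite{LSW}. On $U_{c/2}$ we have the Riesz decomposition
$$
\xi_1=h-4\pi\int_\Gamma G(\cdot,p')\,d\mathcal H^1(p'),\qquad\cP h=0,\qquad\xi_1\le h\le C .
$$
At a point of $U_{c/4}$ with $r\ge c/8$ we have $h\ge s-\xi_2\ge-C$. So $|h|\le C$ on $U_{c/4}$ by the Harnack inequality. By the De Giorgi--Nash estimate, for some $\gamma>0$ the oscillation of $G(\cdot,p')$ on $U_{R/16}$ is at most $CR^\gamma|p-p'|^{-1-\gamma}$. For $p'\in\Gamma$ we have $|p-p'|\ge(|p|+|p'|)/2$, so this bound has a bounded integral over $\Gamma$. Thus the oscillation of $\xi_1$ on $U_{R/16}$ is bounded.

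Now divide lengths by $R$, and replace $V,A$ by $RV,RA$. The equations are unchanged, and $\int A^2V\le C$ over the ball, by (\ref{lebrun}). We apply the interior estimates of linear theory \cite{GT,Sta} several times, shrinking the ball each time.

First, $\xi_1$ is bounded in $C^\gamma$ modulo constants. As $V=\partial_y\xi_1\ge0$, on every small ball of radius $\sigma$ we get
$$
\int V\le C\sigma^{2+\gamma},\qquad\int|A|V\le C\sigma^{1+\gamma/2}.
$$
So the Green potential of $A\kappa V$ on such a ball is $O(\sigma^{\gamma/2})$. Together with the De Giorgi--Nash oscillation estimate, this bounds $\log\kappa$ in a H\"older space. The Schauder estimate for divergence form equations now gives $|\partial\xi_1|\le C$, and in particular $V\le C$. Then $A\kappa V$ is bounded in $L^2$, so $\partial\kappa$ is bounded in $L^6$. Finally, $V$ is a positive solution of $\cP V+\partial_y(\kappa_yV)=0$. Since $6>3$, it obeys the Harnack inequality.

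Scaling back, we have the asserted upper bounds, and the values of $V$ on a ball of radius $R/C$ about $p$ are comparable. For $R\le c/4$, test the last equation in (\ref{system}) against a cut-off function that equals $1$ on $\{|p|\le R\}$ and vanishes outside $\{|p|\le2R\}$. This gives $4\pi\le CR^{-2}\int_{\{R\le|p|\le2R\}}V$. By the Harnack inequality, $V\ge(CR)^{-1}$ on this annulus. The remaining points of the bounded connected set $\pi(K)$ are reached by Harnack chains of bounded length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{metric}]
Let $K_\epsilon\subset P^*$ be the set where $\ell_b\ge\epsilon$ for all edges not passing through the vertex. For a fixed small $\epsilon$, these sets cover $P$ as the vertex varies. Apply Proposition \ref{quotient} to $K_{\epsilon/2}$. Consider $x\in K_\epsilon$ in the interior of $P$, with image $p$ and, say, $y\ge0$.

If $x_2$ is small, the segment from $x$ to the edge in the direction $(-1,-1)$ lies in $K_{\epsilon/2}$. Then (\ref{lebrun}) gives
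$$
x_2\sim\int_0^r\frac{r'\,dr'}{\sqrt{y^2+r'^2}}\sim\frac{r^2}{|p|},\qquad x_1=y+x_2\sim|p| .
$$
If $x_2$ is not small, then $x_1,x_2,r,|p|\sim1$, and these relations hold as well. Since $u_{ii}=|\nabla\xi_i|^2$ and $\xi_2=2\log(r/2)-\xi_1$, we obtain from (\ref{lebrun})
$$
u_{11}\le\frac C{|p|}\le\frac C{x_1},\qquad u_{22}\le\frac{C|p|}{r^2}\le\frac C{x_2},\qquad\det D^2u=\frac4{\kappa r^2}\sim\frac1{x_1x_2}.
$$
Hence $D^2u$ is comparable to $\operatorname{diag}(1/x_1,1/x_2)$ on $K_\epsilon$. So is $D^2u_0$.
\end{proof}

\section{Main Theorem}
It remains to improve the exponent in the $L^2$ bound for the scalar curvature.

\begin{prop}\label{Lp}
Let $u(t)$ solve (\ref{flow}) on $[0,T)$, $T\le\infty$. If (\ref{slow}) holds and $\|u(t)\|$ is bounded, then $\|A(t)\|_p$ is bounded for some $p>2$.
\end{prop}

\begin{proof}
By Proposition \ref{general} and Theorem \ref{metric}, all the $H_t$ are uniformly comparable to $(D^2u_0)^{-1}$. So for a fixed function $f$, the norms $\|\cD f\|$ taken at different times are comparable. Let $t<s$. By (\ref{test}) with $f=B_t$,
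\begin{align*}
E(t)-E(s)+\|B_t-B_s\|^2&=2\int(B_t-B_s)B_t\\
&\le C\|\cD B_t\|\big((s-t)(E(t)-E(s))\big)^{1/2}.
\end{align*}
Therefore
\begin{equation}\label{hole}
E(t)-E(s)+\|B_t-B_s\|^2\le C(s-t)\|\cD B_t\|^2 .
\end{equation}
We only need to consider $s\ge T_0=\min\{1,T/2\}$. The function $\epsilon(h)=E(s-h)-E(s)$ satisfies $\epsilon\le Ch\epsilon'$ on $(0,T_0]$. Hence $\epsilon(h)\le Ch^\gamma$ for some $\gamma\in(0,1]$ independent of $s$.

For small $h$, choose $t\in[s-2h,s-h]$ with $\|\cD B_t\|^2\le Ch^{\gamma-1}$. Then $\|B_t-B_s\|^2\le Ch^\gamma$ by (\ref{hole}). Regard $B_t$ as a function on the fixed K\"ahler manifold $(X,\omega_0)$ through its moment map. The elliptic estimate for the Lichnerowicz operator of $\omega_0$ and the Sobolev inequality give $\|B_t\|_4\le C(1+\|\cD B_t\|)\le Ch^{-1/2}$. Thus
$$
|\{|B_s|>\lambda\}|\le C(h^\gamma\lambda^{-2}+h^{-2}\lambda^{-4}).
$$
Taking $h=\lambda^{-1/2}$ for large $\lambda$ bounds this by $C\lambda^{-2-\gamma/2}$. So any $p<2+\gamma/2$ will do.
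\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) The flow preserves torus invariance, by uniqueness. Suppose its maximal existence time $T$ is finite, and take $\alpha=\underline A$. Then $\|u(t)\|\le\|u(0)\|+T E(0)^{1/2}$, and (\ref{slow}) holds by Theorem \ref{gradient}. Proposition \ref{Lp} and Theorem \ref{LZZ} extend the flow past $T$, a contradiction. The stated estimates express the smoothness of the solution on $X\times[0,T]$ for each finite $T$.

(2) By Calabi's theorem \cite{Ca2}, after an automorphism we may assume that the extremal metric is torus invariant. Let $u_*$ be its symplectic potential and $H_*=(D^2u_*)^{-1}$. Its scalar curvature is an affine function, which we take as $\alpha$. Then (\ref{flow}) is the modified Calabi flow, and it exists for all time by (1). By (\ref{parts}),
\begin{align*}
\frac12\frac d{dt}\|u-u_*\|^2&=-\int(H_*-H):(D^2u-D^2u_*)\le0,\\
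\frac d{dt}\int\cK(u_*,u)&=-\int(H_*-H):D^2B=-E(t).
\end{align*}
The first line shows that $\|u(t)\|$ is bounded. The second shows that the nonincreasing function $E$ is integrable, so $\|A-\alpha\|\le c_0/2$ for large $t$. By (\ref{crude}), the area of $\{|Du(t)|>\Lambda\}$ tends to zero as $\Lambda\to\infty$, uniformly in $t$. Hence $\Lambda(u(t))$ is bounded on $[0,\infty)$, and Lemma \ref{gap} gives (\ref{slow}) with $\Lambda_j=j$.

By Proposition \ref{Lp}, $\|A(t)\|_p$ is bounded on $[0,\infty)$ for some $p>2$. The imaginary part of the extremal vector field lies in the Lie algebra of the torus, so it preserves $\omega$. Theorem \ref{LZZ} now gives exponential convergence to an extremal metric.
\end{proof}

\end{document}
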